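# The homeomorphism classification of Bohr topologies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G^\#$ denote an abelian group $G$ with its Bohr topology. We prove that every continuous map $G^\#\to H^\#$ is, near each point, pieced together from finitely many local homomorphisms. This gives a complete solution of van Douwen's homeomorphism problem: for infinite $G$ and $H$, the spaces $G^\#$ and $H^\#$ are homeomorphic if and only if the compact dual groups are locally isomorphic. Equivalently, $G/A\cong H/B$ for some finitely generated subgroups $A,B$ of equal rank. In particular, $\mathbb Z^\#$, $(\mathbb Z^2)^\#$ and $\mathbb Q^\#$ are pairwise non-homeomorphic, and Kunen's question on bounded groups has a positive answer. We also determine when $G^\#$ embeds in $H^\#$ and which subgroups are retracts. This answers van Douwen's subgroup retract question negatively.

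## 1. Introduction

All groups are abelian, and "rank" means torsion-free rank. Put $\mathbb T=\mathbb R/\mathbb Z$. For a discrete group $G$, let $\widehat G=\operatorname{Hom}(G,\mathbb T)$ be its compact dual. The *Bohr topology* is the weakest topology on $G$ making all characters continuous, and $G^\#$ is the resulting topological group.

Thus $G^\#$ is the space of characters of the compact group $X=\widehat G$ under pointwise convergence. Hart and Kunen [HK2] study limits of sequences of these characters. Here we determine exactly how much of $X$ this topological space remembers.

### Previous results

Van Douwen asked whether $G^\#$ and $H^\#$ are homeomorphic whenever $|G|=|H|$; see [D, Question 4.1]. The main known results are as follows.

* Kunen [K] and, independently, Dikranjan and Watson [DW] gave counterexamples. Kunen distinguished the groups $\bigoplus_\omega\mathbb Z/p$ for different primes $p$.
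* Givens and Kunen [GK] proved that being *bounded* (of finite exponent) is a topological invariant. They also solved the classification problem when one of the groups has prime exponent. Further invariants of bounded groups were found by de Leo and Dikranjan [LD].
* Hart and Kunen [HK1] proved that *almost isomorphic* infinite groups, meaning groups with isomorphic subgroups of finite index, have homeomorphic Bohr topologies.
* Comfort, Hernández and Trigos-Arrieta [CHT] used continuous cross sections to show that $\mathbb Q^\#$ is homeomorphic to $(\mathbb Z\times\mathbb Q/\mathbb Z)^\#$. So the converse of the Hart–Kunen theorem fails in general. See [FHH] for recent work on cross sections.

To my knowledge, it has remained open whether that converse holds for bounded groups (Kunen's question), and whether $\mathbb Z^\#$ is homeomorphic to $\mathbb Q^\#$ or to $(\mathbb Z^2)^\#$. The same is true of van Douwen's question [vD] whether every countable subgroup of $G^\#$ is a retract. Gladdines [Gl] showed that a countable closed *subset* need not be one. See [D, DS] for surveys of these problems.

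### New results

A *local homomorphism* from a topological group to a group is a map $a$, defined on an open neighbourhood $U$ of $0$, such that $a(x+y)=a(x)+a(y)$ whenever $x,y,x+y\in U$. For example, fix $\alpha\in\mathbb R$. Rounding $\alpha n$ to the nearest integer is a local homomorphism from $\mathbb Z^\#$ to $\mathbb Z$ on the set where $\operatorname{dist}(\alpha n,\mathbb Z)<1/3$.

**Theorem A (rigidity).** *Let $U\subseteq G^\#$ be open. A map $f:U\to H^\#$ is continuous if and only if, for every $z\in U$, there are finitely many local homomorphisms $a_1,\dots,a_n$ from $G^\#$ to $H$ such that*
$$f(z+x)-f(z)\in\{a_1(x),\dots,a_n(x)\}\qquad\text{for all $x$ near }0.$$
*If $f$ is continuous, one can take $n=1$ for all $z$ in a dense open subset of $U$.*

**Theorem B (homeomorphisms).** *For infinite groups $G,H$, the following are equivalent.*

1. *$G^\#$ and $H^\#$ are homeomorphic.*
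2. *Some nonempty open subsets of $G^\#$ and $H^\#$ are homeomorphic.*
3. *There are finitely generated subgroups $A\le G$ and $B\le H$ of equal rank with $G/A\cong H/B$.*
4. *The compact groups $\widehat G$ and $\widehat H$ are locally isomorphic.*

**Theorem C (embeddings).** *For infinite groups $G,H$, the following are equivalent.*

1. *$G^\#$ is homeomorphic to a subspace of $H^\#$.*
2. *Some nonempty open subset of $G^\#$ admits a continuous injection into $H^\#$.*
3. *There are finitely generated subgroups $A\le G$ and $B\le H$ with $\operatorname{rk}A\le\operatorname{rk}B$ such that $G/A$ is isomorphic to a subgroup of $H/B$.*

**Theorem D (retracts).** *For a subgroup $H\le G$, the following are equivalent.*

1. *$H^\#$ is a retract of the space $G^\#$.*
2. *The quotient map $G^\#\to(G/H)^\#$ has a continuous section.*
3. *There is a finitely generated $A\le H$ such that $H/A$ is a direct summand of $G/A$.*

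**Corollary E.**

1. *Rank and finite generation are topological invariants of $G^\#$. The groups $\mathbb Q,\ \mathbb Q/\mathbb Z,\ \mathbb Z,\ \mathbb Z^2,\ \mathbb Z^3,\dots$ have pairwise non-homeomorphic Bohr topologies.*
2. *Two infinite bounded groups have homeomorphic Bohr topologies if and only if they are almost isomorphic.*
3. *Countable groups give exactly $2^{\aleph_0}$ homeomorphism types of Bohr topologies.*
4. *For $G=\bigoplus_\omega\mathbb Z/4$, the subgroup $2G$ is not a retract of $G^\#$.*

### Method

The earlier negative results rest on partition theorems and chromatic numbers. We use orthogonality of characters and discard sets of density zero, as Hart and Kunen do in [HK2, §2].

Continuity of $f$ at one point forces its graph, near that point and outside a set of density zero, to consist of large Fourier coefficients of certain measures on $\widehat G\times\widehat H$. We show that these large coefficients lie on finitely many locally affine graphs. When $f$ is continuous everywhere, the exceptional set is open, and so it is empty.

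Several ingredients have classical sources. Counting additive quadruples to detect affine structure follows Gowers [Go]. Using the atoms of a measure to obtain a Bohr neighbourhood goes back to Bogolyubov and Følner [F]. Lemma 3 is a cut-and-project construction in the sense of Meyer [M]. The statement of Theorem A is analogous to Cohen's theorem [C] on homomorphisms of group algebras.

### Conventions

For $t\in\mathbb T$, write $e(t)=e^{2\pi it}$ and let $\|t\|$ be the distance to $0$. We use basic harmonic analysis as in [R], and the following standard facts.

The group $G^\#$ is Hausdorff, and finitely many translates of any nonempty open set cover it. Every homomorphism from $G^\#$ to a compact group or to an $H^\#$ is continuous. Subgroups inherit their own Bohr topology, subgroups of finite index are open, and $(G\times H)^\#=G^\#\times H^\#$.

Also, $G^\#$ has a base of clopen sets. Indeed, $\mathbb Q/\mathbb Z$ is an algebraic direct summand of $\mathbb T$. So every character is a sum of two characters with values in proper subgroups of $\mathbb T$, and such subgroups are zero-dimensional.

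## 2. Local homomorphisms

We first show that a local homomorphism lifts to a homomorphism on a covering group. Let $|\cdot|$ be the maximum norm on $\mathbb R^d$.

**Lemma 1.** *Let $a:U\to H$ be a local homomorphism from $G^\#$. There are a subgroup $G_0\le G$ of finite index, a homomorphism $\chi:G_0\to\mathbb T^d$ with dense image ($d\ge0$), and $\delta\in(0,1/8)$ with the following property. Put*
$$E=\{(x,t)\in G_0\times\mathbb R^d:\chi(x)=t+\mathbb Z^d\},$$
*let $p:E\to G_0$ and $s:E\to\mathbb R^d$ be the projections, and put $E_r=\{g\in E:|s(g)|<r\}$. Then $p(E_\delta)\subseteq U$, and there is a homomorphism $q:E\to H$ with $q=a\circ p$ on $E_\delta$.*

Note that $p$ is onto, $\ker p\cong\mathbb Z^d$, and $s(E)$ is dense. Moreover, $p$ maps $E_\delta$ bijectively onto an open neighbourhood of $0$ in $G^\#$.

*Proof.* The set $U$ contains the preimage of a neighbourhood of $0$ under some homomorphism $\psi:G\to\mathbb T^k$. The identity component of $\overline{\psi(G)}$ is a torus, open and of finite index in $\overline{\psi(G)}$. Identify it with $\mathbb T^d$, let $G_0$ be its preimage, and put $\chi=\psi|_{G_0}$. Choose $\delta<1/8$ with $p(E_{4\delta})\subseteq U$. Then $b=a\circ p$ satisfies $b(g+g')=b(g)+b(g')$ whenever $g,g',g+g'\in E_{4\delta}$.

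A *chain to $g$* is a sequence $0=g_0,g_1,\dots,g_n=g$ in $E$ with successive differences in $E_\delta$. Since $s(E)$ is dense, there is a chain to every $g$. Define
$$q(g)=\sum_{i=1}^n b(g_i-g_{i-1}).$$
To see that this does not depend on the chain, it suffices to show that the sum vanishes when $g_n=0$.

Take an integer $N>\max_i|s(g_i)|/\delta$. By density, choose $g_{ij}\in E$ for $0\le i\le n$ and $0\le j\le N$ such that
$$|s(g_{ij})-(j/N)s(g_i)|<\delta,\qquad g_{iN}=g_i,\qquad g_{i0}=g_{0j}=g_{nj}=0.$$
Any two vertices of one cell of this grid differ by an element of $E_{4\delta}$. Hence the values of $b$ on the four oriented edges of a cell sum to zero. Summing over all cells proves the claim.

Concatenating chains shows that $q$ is a homomorphism. Chains of length one show that $q=b$ on $E_\delta$. ∎

**Lemma 2.** *Let $a$ be a local homomorphism from $G^\#$ to $H$.*

(a) *The map $a$ is continuous into $H^\#$.*

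(b) *There are a finitely generated $B\le H$ and a homomorphism $\alpha:G\to H/B$ such that $\alpha(x)=a(x)+B$ for $x$ near $0$.*

*Proof.* Use the notation of Lemma 1.

(a) Let $\phi\in\widehat H$. Choose $\xi\in\mathbb R^d$ such that $\phi\circ q=\xi\cdot s \pmod 1$ on $\ker p$. Then $\phi\circ q-\xi\cdot s=\psi\circ p$ for some character $\psi$ of $G_0$. For $x\in p(E_\delta)$ we obtain
$$\phi(a(x))=\psi(x)+\xi\cdot\widetilde\chi(x)\pmod 1,$$
where $\widetilde\chi(x)\in(-\delta,\delta)^d$ lifts $\chi(x)$. The right side is continuous. Thus $a$ is continuous at $0$, and by additivity it is continuous on its whole domain.

(b) Write $G=G_0+F$ with $F$ finitely generated. The group $Z=p^{-1}(F\cap G_0)$ is finitely generated. Put $B=q(Z)$, and let $\alpha$ be the composite $G\to G/F\cong E/Z\to H/B$. ∎

**Lemma 3.** *Let $\Lambda$ be a discrete subgroup of a locally compact group $L$ with $L/\Lambda$ compact, and let $\iota:G\to L$ be a homomorphism. There is a relatively compact open neighbourhood $W$ of $0$ in $L$ such that the conditions*
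$$a(x)\in\Lambda,\qquad \iota(x)-a(x)\in W$$
*uniquely define a local homomorphism $a$ from $G^\#$ to $\Lambda$ with domain $\iota^{-1}(W+\Lambda)$.*

*Proof.* Choose $W$ symmetric with $(W+W+W)\cap\Lambda=\{0\}$. This gives uniqueness and additivity. The domain is open because it is the preimage of an open set under the homomorphism from $G$ to the compact group $L/\Lambda$. ∎

## 3. Large Fourier coefficients

In this section $G$ and $H$ are countable, so their duals are compact and metrizable. Let $\lambda$ be Haar probability measure on $\widehat H$.

Fix a translation-invariant mean $M$ on the bounded functions on $G$. Call $N\subseteq G$ *negligible* if $M(1_N)=0$. Finite unions of negligible sets are negligible. No nonempty open subset of $G^\#$ is negligible, since finitely many of its translates cover $G$.

For a finite positive Borel measure $\nu$ on $\widehat G$, put $\widehat\nu(x)=\int e(\gamma(x))\,d\nu(\gamma)$. We use Wiener's formula
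$$M(\widehat\nu)=\nu(\{0\}).\tag{1}$$
To verify it, take a Følner sequence $(F_n)$ in $G$. The averages over $F_n$ of any nontrivial character tend to zero. By dominated convergence, $|F_n|^{-1}\sum_{z\in F_n}\widehat\nu(x+z)\to\nu(\{0\})$ uniformly in $x$. Now apply $M$.

**Definition.** A set $R\subseteq G\times H$ is *tame* if there are an open neighbourhood $V$ of $0$ in $G^\#$, a negligible set $N$, local homomorphisms $a_1,\dots,a_n:V\to H$, and elements $h_1,\dots,h_n\in H$ such that
$$(x,y)\in R,\ \ x\in V\setminus N\quad\Longrightarrow\quad y=a_i(x)+h_i\ \text{ for some }i.$$
Subsets and finite unions of tame sets are tame.

Let $K\subseteq\widehat H$ be compact, and let $\gamma:K\to\widehat G$, $\phi\mapsto\gamma_\phi$, be continuous. For compact $D\subseteq K$, define
$$T^\gamma_D(x,y)=\int_D e\big(\gamma_\phi(x)-\phi(y)\big)\,d\lambda(\phi)\qquad(x\in G,\ y\in H).$$

**Proposition 4.** *For every $\varepsilon>0$, the set $\{(x,y):|T^\gamma_K(x,y)|\ge\varepsilon\}$ is tame.*

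Call a compact set $D\subseteq K$ *affine* if there are a continuous local homomorphism $\theta:O\to\widehat G$ from $\widehat H$, and elements $u\in\widehat H$ and $\eta\in\widehat G$, such that
$$D\subseteq u+O,\qquad \gamma_\phi=\eta+\theta(\phi-u)\quad(\phi\in D).$$
The proof of Proposition 4 splits $K$ into affine pieces and a remainder. It needs two lemmas.

**Lemma 5.** *If $D$ is affine and $\varepsilon>0$, then $\{|T^\gamma_D|\ge\varepsilon\}$ is tame.*

*Proof.* Let $\Sigma$ be the abstract group $\widehat G\times\widehat H$, with the topology whose basic neighbourhoods of $0$ are
$$\{(\theta(t),t):t\in O'\},\qquad O'\subseteq O\text{ a neighbourhood of }0.$$
Since $\theta$ is a local homomorphism, this is a Hausdorff group topology. Both coordinate projections are continuous. The second projection $\pi:\Sigma\to\widehat H$ is onto, open, and injective near $0$. Thus it is a local homeomorphism, $\Sigma$ is locally compact, and $\ker\pi$ is discrete.

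Let $L=\widehat\Sigma$. The two projections induce homomorphisms $\iota:G\to L$ and $j:H\to L$. By duality, $j$ is injective and $j(H)=(\ker\pi)^\perp$. This subgroup is discrete, being dual to the compact group $\Sigma/\ker\pi$. The quotient $L/j(H)$ is compact, being dual to $\ker\pi$.

The set $\widetilde D=\{(\gamma_\phi,\phi):\phi\in D\}$ is compact in $\Sigma$, because $t\mapsto(\theta(t),t)$ is continuous from $O$ to $\Sigma$. Normalize Haar measure $m$ on $\Sigma$ so that $\pi$ is locally measure preserving. Then $\pi$ carries $m|_{\widetilde D}$ to $\lambda|_D$, so
$$T^\gamma_D(x,y)=\int_{\widetilde D}e\big((\iota(x)-j(y))(\sigma)\big)\,dm(\sigma).$$
By the Riemann–Lebesgue lemma on $\Sigma$, there is a compact $C\subseteq L$ such that $|T^\gamma_D(x,y)|\ge\varepsilon$ implies $\iota(x)-j(y)\in C$.

Lemma 3 gives a local homomorphism $a:V\to H$ and a relatively compact $W\subseteq L$ with $\iota(x)-j(a(x))\in W$ on $V$. If $x\in V$ and $|T^\gamma_D(x,y)|\ge\varepsilon$, then
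$$j(y-a(x))\in(W-C)\cap j(H).$$
The set on the right is finite. ∎

**Lemma 6.** *Let $D\subseteq K$ be compact. Suppose that*
$$\{(u,v,w)\in D^3:\ u+v-w\in D,\ \ \gamma_u+\gamma_v=\gamma_w+\gamma_{u+v-w}\}$$
*has positive $\lambda^3$-measure. Then $D$ contains an affine set of positive measure.*

*Proof.* By Fubini's theorem, fix $w$ for which the section $Q\subseteq D^2$ has positive measure. For $(u,v)\in Q$, the sum $\gamma_u+\gamma_v$ depends only on $u+v$.

Approximating $Q$ by a finite disjoint union of rectangles, we find Borel sets $S,S'\subseteq D$ of positive measure with
$$\lambda^2\big(Q\cap(S\times S')\big)>0.99\,\lambda(S)\lambda(S').$$
Translation is continuous in $L^1$. Hence there is an open neighbourhood $O$ of $0$ in $\widehat H$ such that, for every $t\in O$:

* $\lambda(S\setminus(S-t))<0.1\,\lambda(S)$;
* the set of $(u,v)\in S\times S'$ with both $(u+t,v)\in Q$ and $(u,v+t)\in Q$ has measure greater than $0.9\,\lambda(S)\lambda(S')$.

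For a pair $(u,v)$ as in the second condition,
$$\gamma_{u+t}-\gamma_u=\gamma_{v+t}-\gamma_v.$$
Fixing a suitable $v$ by Fubini's theorem, we obtain $\theta(t)\in\widehat G$ such that
$$S_t=\{u\in S:\ u+t\in D,\ \gamma_{u+t}-\gamma_u=\theta(t)\}$$
has measure greater than $0.9\,\lambda(S)$.

Suppose that $t,t',t+t'\in O$. The set $S_t\cap S_{t+t'}\cap(S_{t'}-t)$ omits from $S$ a set of measure less than $0.4\,\lambda(S)$, so it contains a point $u$. Therefore
$$\theta(t+t')=(\gamma_{u+t+t'}-\gamma_{u+t})+(\gamma_{u+t}-\gamma_u)=\theta(t')+\theta(t).$$
Thus $\theta$ is a local homomorphism. Uniform continuity of $\gamma$ makes $\theta$ continuous at $0$, and hence on $O$.

The Borel set $\{(u,t):t\in O,\ u\in S_t\}$ has positive measure. So for some $u$, the identity $\gamma_{u+t}=\gamma_u+\theta(t)$ holds on a set of $t\in O$ of positive measure. Take a compact subset of positive measure and translate it by $u$. ∎

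*Proof of Proposition 4.* Choose a maximal disjoint family of affine subsets of $K$ of positive measure. It is countable. Choose finitely many members $D_1,\dots,D_r$, and a compact set $D_0\subseteq K$ disjoint from every member of the family, such that
$$\lambda\big(K\setminus(D_0\cup\dots\cup D_r)\big)<\varepsilon/2.$$
Put $\varepsilon'=\varepsilon/(2r+2)$. Then
$$\{|T^\gamma_K|\ge\varepsilon\}\subseteq\bigcup_{i=0}^r\{|T^\gamma_{D_i}|\ge\varepsilon'\}.$$
The sets with $i\ge1$ are tame by Lemma 5.

For $i=0$, let $g_x(\phi)=e(\gamma_\phi(x))$ on $D_0$, and let $g_x=0$ elsewhere. Its Fourier coefficients are $T^\gamma_{D_0}(x,y)$, $y\in H$. Parseval's identity for $g_x*g_x$ gives
$$\sum_{y\in H}|T^\gamma_{D_0}(x,y)|^4=\int_{\{u,\,v,\,w,\,u+v-w\,\in D_0\}}e\big((\gamma_u+\gamma_v-\gamma_w-\gamma_{u+v-w})(x)\big)\,d\lambda^3(u,v,w).$$
By (1), the mean of this function of $x$ is the measure of the set in Lemma 6 for $D=D_0$. By maximality, $D_0$ has no affine subset of positive measure. So the mean is zero. Hence
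$$\{x:\ |T^\gamma_{D_0}(x,y)|\ge\varepsilon'\text{ for some }y\}$$
is negligible, and the set with $i=0$ is also tame. ∎

We now connect these Fourier coefficients with continuity.

**Proposition 7.** *Let $U$ be an open neighbourhood of $0$ in $G^\#$. If $f:U\to H^\#$ is continuous at $0$ and $f(0)=0$, then the graph of $f$ is tame.*

*Proof.* For $k\ge2$, let $R_k$ be the set of $(\phi,\chi_1,\dots,\chi_k)\in\widehat H\times\widehat G^k$ such that, for every $x\in G$,
$$\max_i\|\chi_i(x)\|<1/k\quad\Longrightarrow\quad x\in U\ \text{ and }\ \|\phi(f(x))\|\le1/6.\tag{2}$$
Each $R_k$ is closed. By continuity at $0$, the projections of the $R_k$ cover $\widehat H$. Fix $k$ for which the projection has positive measure.

A continuous surjection between compact metrizable spaces has a Borel right inverse. Together with Lusin's theorem, this gives a compact $K\subseteq\widehat H$ with $\lambda(K)>0$ and a continuous map $\chi:K\to\widehat G^k$ such that $(\phi,\chi_\phi)\in R_k$ for all $\phi\in K$.

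Consider the tent function on $\mathbb T^k$,
$$\Delta(t)=\prod_{i=1}^k\max(0,1-k\|t_i\|)=\sum_{n\in\mathbb Z^k}b_n\,e(n\cdot t).$$
Each factor equals $k\,1_I*1_I$, where $I=[-\frac1{2k},\frac1{2k}]$. Hence $b_n\ge0$, $\sum_n b_n=1$ and $b_0>0$. Define
$$P(x,y)=\int_K\Delta(\chi_\phi(x))\,e(-\phi(y))\,d\lambda(\phi)=\sum_n b_n\,T_K^{\,n\cdot\chi}(x,y).\tag{3}$$
By (2), $\operatorname{Re}e(-\phi(f(x)))\ge1/2$ whenever $\Delta(\chi_\phi(x))\ne0$. Therefore
$$\operatorname{Re}P(x,f(x))\ge\tfrac12P(x,0)\qquad(x\in U).\tag{4}$$

We next bound $P(x,0)$ from below. We have $P(x,0)=\widehat\nu(x)$ for the positive measure
$$\nu=\sum_n b_n\,(n\cdot\chi)_*(\lambda|_K)$$
on $\widehat G$. The term $n=0$ shows that $\nu(\{0\})\ge c$, where $c=b_0\lambda(K)>0$. Split $\nu$ into its atomic part $\nu'$ and its nonatomic part $\nu''$.

The function $\widehat{\nu'}$ is an absolutely convergent sum of characters, so it is continuous on $G^\#$. Its value at $0$ is at least $c$. Thus $\operatorname{Re}\widehat{\nu'}>3c/4$ on an open neighbourhood $V\subseteq U$ of $0$.

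By (1), $M(|\widehat{\nu''}|^2)$ equals the $(\nu''\times\nu'')$-measure of the diagonal, which is zero. Thus $|\widehat{\nu''}|<c/4$ outside a negligible set $N$.

It follows that $P(x,0)>c/2$ on $V\setminus N$. By (4), $|P(x,f(x))|>c/4$ there.

Choose a finite $J\subseteq\mathbb Z^k$ with $\sum_{n\notin J}b_n<c/8$. Since $|T_K^{\,n\cdot\chi}|\le1$, equation (3) shows that for every $x\in V\setminus N$ there is $n\in J$ with
$$|T_K^{\,n\cdot\chi}(x,f(x))|\ge c/8.$$
By Proposition 4, the graph of $f$ over $V\setminus N$ lies in a finite union of tame sets. Hence the graph of $f$ is tame. ∎

## 4. Proof of Theorem A

The stated local condition implies continuity, by Lemma 2(a). Conversely, let $f$ be continuous. After translating, we may assume that $z=0$ and $f(0)=0$.

**Countable groups.** Suppose that $G$ is countable. Replacing $H$ by the subgroup generated by $f(U)$, we may assume that $H$ is countable too. By Proposition 7, there are an open neighbourhood $V\subseteq U$ of $0$, local homomorphisms $a_1,\dots,a_n:V\to H$, and $h_1,\dots,h_n\in H$ such that
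$$\{x\in V:\ f(x)\ne a_i(x)+h_i\text{ for every }i\}$$
is negligible. This set is open, because $f$ and the $a_i$ are continuous. It is therefore empty.

If $h_i\ne0$, then $f$ and $a_i+h_i$ differ at $0$, and hence near $0$. Shrinking $V$ removes these indices and gives the required conclusion.

**Arbitrary groups.** Call a countable subgroup $S\le G$ *$k$-good* if there is $\chi^S\in\widehat G^k$ such that
$$V_S=\{x\in S:\max_i\|\chi^S_i(x)\|<1/k\}$$
is contained in $U$, and there are local homomorphisms $a^S_1,\dots,a^S_k:V_S\to H$ with $f(x)\in\{a^S_1(x),\dots,a^S_k(x)\}$ on $V_S$.

Characters of subgroups extend to $G$. So, by the countable case, every countable subgroup is $k$-good for some $k$. Subgroups of $k$-good groups are $k$-good. It follows that one $k$ works for all countable subgroups: otherwise, choose a counterexample for each $k$ and consider the countable group they generate. Fix such a $k$.

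Take an ultrafilter $\mathcal U$ on the set of countable subgroups which contains $\{S:x\in S\}$ for every $x\in G$. Let $\chi=\lim_{\mathcal U}\chi^S$ in the compact group $\widehat G^k$, and put
$$V=\{x\in G:\max_i\|\chi_i(x)\|<1/k\}.$$
Every $x\in V$ belongs to $V_S$ for $\mathcal U$-almost all $S$. In particular, $V\subseteq U$.

Let $H^*$ be the ultrapower of $H$ by $\mathcal U$, with $H$ embedded diagonally. The formulas $a_i(x)=[a_i^S(x)]_{\mathcal U}$ define local homomorphisms $V\to H^*$. The sets
$$Z_i=\{x\in V:f(x)=a_i(x)\}\qquad(1\le i\le k)$$
cover $V$. They are closed in $V$, by Lemma 2(a) applied with target $H^*$.

The $Z_i$ with nonempty interior already cover $V$. Indeed, the complement in $V$ of their union is open and is covered by finitely many nowhere dense sets. If $w$ is an interior point of $Z_i$, then for $x$ near $0$,
$$a_i(x)=a_i(w+x)-a_i(w)=f(w+x)-f(w)\in H.\tag{5}$$
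So each of these $a_i$ takes values in $H$ near $0$. This proves the first assertion of the theorem.

Equation (5) also shows that one local homomorphism suffices at every interior point of every $Z_i$. These points form a dense open subset of $V$. Since $z$ was arbitrary, the last assertion follows. ∎

## 5. Homeomorphisms and embeddings

Write $\approx$ for homeomorphism. The next lemma contains the two known constructions that we need. Part (a) is from [CHT] and part (b) is from [HK1]. We include proofs for completeness.

**Lemma 8.**

(a) *If $A\le G$ is finitely generated, then $G^\#\to(G/A)^\#$ has a continuous section, and $G^\#\approx A^\#\times(G/A)^\#$.*

(b) *If $P$ is an infinite group and $F$ is a finite group, then $(P\times F)^\#\approx P^\#$.*

*Consequently, if $G$ is infinite and $A\le G$ is finitely generated of rank $r$, then*
$$G^\#\approx(\mathbb Z^r\times G/A)^\#.\tag{6}$$

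*Proof.* (a) Embed $A$ as a discrete subgroup with compact quotient in some $L=\mathbb R^r\times\mathbb T^m$. Since $L$ is divisible, the embedding extends to a homomorphism $\iota:G\to L$. Lemma 3 gives a local homomorphism $a:V\to A$ with $V+A=V$ and $a(x+h)=a(x)+h$ for $h\in A$.

The set $V/A$ is open in $(G/A)^\#$, being the preimage of an open subset of $L/A$. The map $x+A\mapsto x-a(x)$ is a section over $V/A$. It is a local homomorphism, so it is continuous by Lemma 2(a).

Choose a clopen neighbourhood of $0$ inside $V/A$. Finitely many of its translates cover $G/A$, and each carries a continuous section. Refining them to a clopen partition gives a global continuous section $\sigma$. The required homeomorphism is $x\mapsto(x-\sigma(x+A),\,x+A)$.

(b) The group $P$ has a countably infinite quotient $C$. To obtain one, embed a countably infinite subgroup of $P$ in a countable divisible group, and extend the embedding to a homomorphism on $P$.

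We construct clopen partitions of $C^\#\times F$ and $C^\#$ by back-and-forth, using fixed enumerations of both spaces. At each stage, finitely many clopen pieces have been removed from each side, and both remainders are nonempty. Choose the first remaining point on one side, alternating sides, and any remaining point on the other. Call these points $(x,t)$ and $y$. Nonempty open sets are infinite, so there is a clopen neighbourhood $W$ of $0$ such that $(x+W)\times\{t\}$ and $y+W$ are proper subsets of the respective remainders. Match these two pieces and remove them.

Pull the resulting partitions back to $P^\#\times F$ and $P^\#$. Matched pieces are homeomorphic by translation in $P$. These translations combine to give a homeomorphism.

Finally, (6) follows by writing $A\cong\mathbb Z^r\times F$ with $F$ finite. ∎

### Proof of Theorem C and of the equivalence of B(1)–B(3)

In both theorems, (3) implies (1) by formula (6), and (1) trivially implies (2). We prove the two implications (2)⇒(3) together.

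Let $f$ be a continuous injection from a nonempty open subset of $G^\#$ into $H^\#$. By Theorem A, there is a point $z$ such that
$$a(x)=f(z+x)-f(z)$$
is an injective local homomorphism on some open neighbourhood of $0$. Apply Lemma 1 to $a$, and put $H_0=q(E)$.

Both $a$ and $p|_{E_\delta}$ are injective, so $\ker q\cap E_\delta=\{0\}$. Hence $s$ maps $\ker q$ injectively onto a discrete subgroup of $\mathbb R^d$. Thus
$$\ker p\cong\mathbb Z^d,\qquad \ker q\cong\mathbb Z^{d'},\qquad d'\le d.$$

*Claim. If $f$ is a homeomorphism onto an open set, then $H_0$ has finite index in $H$ and $d'=d$.*

In this case $q(E_\delta)=a(p(E_\delta))$ is a nonempty open subset of $H^\#$ contained in $H_0$. So $H_0$ has finite index, and finitely many translates of $q(E_\delta)$ cover $H_0$.

Suppose that $d'<d$. Choose a nonzero linear functional $\xi$ on $\mathbb R^d$ vanishing on $s(\ker q)$. Then $\xi\circ s=h\circ q$ for a homomorphism $h:H_0\to\mathbb R$. It is nonzero because $s(E)$ is dense. It is bounded on $q(E_\delta)$, and hence on $H_0$. A nonzero homomorphism into $\mathbb R$ cannot be bounded, so the claim follows.

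Now choose a finitely generated $F\le G$ with $G=G_0+F$. For Theorem B, choose a finitely generated $F'\le H$ with $H=H_0+F'$. For Theorem C, put $F'=0$. Define the finitely generated groups
$$Z=p^{-1}(F\cap G_0)+q^{-1}(F'\cap H_0),\qquad A=F+p(Z),\qquad B=F'+q(Z).$$
The group $Z$ contains both kernels. Also $A\cap G_0=p(Z)$ and $B\cap H_0=q(Z)$. Consequently
$$G/A\;\cong\;G_0/p(Z)\;\cong\;E/Z\;\cong\;H_0/q(Z)\;\cong\;(H_0+F')/B\;\le\;H/B.$$
In both cases $p(Z)$ has finite index in $A$, and $q(Z)$ has finite index in $B$. Therefore
$$\operatorname{rk}A=\operatorname{rk}Z-d\;\le\;\operatorname{rk}Z-d'=\operatorname{rk}B.$$
This proves C(3). In the setting of Theorem B we have $H_0+F'=H$ and $d=d'$, which gives B(3). ∎

### Proof of the equivalence of B(3) and B(4)

Let $A\le G$ be finitely generated, say $A=F\oplus\mathbb Zx_1\oplus\dots\oplus\mathbb Zx_r$ with $F$ finite and $r=\operatorname{rk}A$. Choose a homomorphism $\ell:G\to\mathbb R^r$ sending $x_1,\dots,x_r$ to the standard basis. The homomorphism
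$$A^\perp\times\mathbb R^r\to\widehat G,\qquad(\phi,t)\mapsto\phi+t\cdot\ell \pmod 1,$$
maps $A^\perp\times(-\frac12,\frac12)^r$ homeomorphically onto the open set
$$\{\psi\in\widehat G:\ \psi|_F=0,\ \|\psi(x_i)\|<\tfrac12\text{ for all }i\}.$$
So $\widehat G$ is locally isomorphic to $\widehat{G/A}\times\mathbb R^r$. This proves (3)⇒(4).

Conversely, let $\theta:O\to\widehat H$ be a local isomorphism from $\widehat G$. Shrink $O$ to a set of the form $\{\phi:\|\phi(x_i)\|<\varepsilon,\ i\le n\}$, and let $A=\langle x_1,\dots,x_n\rangle$. Then $O+A^\perp=O$. The map $\theta$ takes $A^\perp$ isomorphically onto a closed subgroup of $\widehat H$, which is $B^\perp$ for some $B\le H$. By duality, $G/A\cong H/B$.

Moreover, $\theta$ takes cosets of $A^\perp$ in $O$ onto cosets of $B^\perp$. It therefore induces a local isomorphism between $\widehat A=\widehat G/A^\perp$ and $\widehat B=\widehat H/B^\perp$. Hence $\widehat B$ is a compact Lie group of dimension $\operatorname{rk}A$. This means that $B$ is finitely generated of that rank. Theorem B is proved. ∎

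## 6. Retracts and consequences

*Proof of Theorem D.*

(3)⇒(2). Compose a homomorphic section $G/H\to G/A$ with the continuous section $(G/A)^\#\to G^\#$ from Lemma 8(a).

(2)⇒(1). Translating by an element of $H$, we may assume that the section $\sigma$ satisfies $\sigma(0)=0$. Then $x\mapsto x-\sigma(x+H)$ is a retraction onto $H$.

(1)⇒(3). Apply Theorem A at $0$ to a retraction $G^\#\to H^\#$. We obtain local homomorphisms $a_1,\dots,a_n:V\to H$ such that the relatively closed sets
$$\{x\in V\cap H:a_i(x)=x\}$$
cover $V\cap H$. One of these sets has an interior point in $H^\#$. By additivity, the corresponding $a_i$ is the identity on a neighbourhood of $0$ in $H^\#$.

Apply Lemma 2(b) to this $a_i$, obtaining a finitely generated $B\le H$ and a homomorphism $\alpha:G\to H/B$. The homomorphism
$$H\to H/B,\qquad x\mapsto\alpha(x)-(x+B),$$
vanishes near $0$. Its kernel therefore has finite index, and its image is finite. Write the image as $A/B$. Then $A$ is finitely generated, and the composite $G\to H/B\to H/A$ restricts to the quotient map on $H$. It induces a homomorphic projection of $G/A$ onto $H/A$. ∎

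*Proof of Corollary E.*

(1) Condition B(3) preserves rank and finite generation. These two invariants distinguish the listed groups.

(2) Isomorphic subgroups of finite index give B(2). Conversely, suppose that $G,H$ are bounded and satisfy B(3). Then $A$ and $B$ are finite. Bounded groups are direct sums of finite cyclic groups, so there are subgroups $G_1\le G$ and $H_1\le H$ of finite index with $G_1\cap A=0$ and $H_1\cap B=0$. Both embed with finite index in $G/A\cong H/B$. The intersection of their images is isomorphic to a subgroup of finite index in each of $G$ and $H$.

(3) For each nonempty set $S$ of primes, let $G_S=\bigoplus_{p\in S}\mathbb Z(p^\infty)$. Its finitely generated subgroups are finite. In any quotient by a finite subgroup, the $p$-primary component is infinite exactly when $p\in S$. By Theorem B, the spaces $G_S^\#$ are pairwise non-homeomorphic. There are only $2^{\aleph_0}$ countable groups up to isomorphism, so the count is exact.

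(4) Let $H=2G$, and let $A\le H$ be finitely generated, hence finite. The group $H/A=2(G/A)$ is nonzero and has exponent $2$. Every homomorphism $G/A\to H/A$ therefore vanishes on $H/A$. So $H/A$ is not a direct summand of $G/A$, and Theorem D applies. ∎
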